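\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Co}{Corollary}[section]
\numberwithin{equation}{section}
\def\theTh{\Roman{section}.\arabic{Th}}
\def\theProp{\Roman{section}.\arabic{Prop}}
\def\theCo{\Roman{section}.\arabic{Co}}
\def\theLm{\Roman{section}.\arabic{Lm}}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bp}{\vec{\Phi}}
\newcommand{\bP}{\vec{\Psi}}
\newcommand{\bh}{\vec{h}}
\newcommand{\bH}{\vec{H}}
\newcommand{\bu}{\vec{u}}
\newcommand{\bW}{\vec{\mathcal{W}}}
\newcommand{\dv}{\,d\mathrm{vol}_g}
\newcommand{\dGH}{d_{\mathrm{GH}}}
\newcommand{\pf}{\noindent{\bf Proof. }}
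\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{The Gradient Flow of Generalised Willmore Energies\\ through Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} {\it We study the $L^2$-gradient flow of scale-invariant curvature energies of closed submanifolds of even dimension $n\ge4$, in any codimension. For every coercive energy, we prove that every smooth immersion generates a unique global flow through singularities. This flow is smooth except at finitely many times. At each of them, the manifold undergoes a connected sum decomposition and loses a definite amount of energy. No smallness or symmetry is assumed. In dimension four, the result applies to the conformally invariant energies $\E_A+\beta\int|\bh_0|^4$ with $\beta>\frac1{12}$, where $\E_A$ is the Graham--Reichert energy. Without coercivity, and in particular for $\E_A$ itself, the flow continues uniquely past any singular time up to which $\int|\bh|^n$ stays bounded.}

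\section{Introduction and Main Results}

\subsection{Brief recap of critical gradient flows in dimension two}

The model for the gradient flow of a scale-invariant energy is Struwe's theorem on harmonic maps from a surface \cite{Str}. Any initial map generates a global solution with finitely many singular times. At each of these, bubbles separate, the energy drops by a fixed amount, and the flow restarts smoothly from the weak limit. The solution is unique provided that no bubble is allowed to reappear, and this proviso is necessary \cite{BDH,Top}. The existence theory extends to polyharmonic maps in their critical dimension \cite{Gas}.

The corresponding problem for surfaces in $\R^m$ is the Willmore flow. Kuwert and Sch\"atzle showed that singularities are caused by concentration of curvature \cite{KS2}. They also proved convergence to a round sphere for small energy \cite{KS1}, and for spheres in $\R^3$ of energy at most $8\pi$ \cite{KS3}. Rough initial data are treated in \cite{KL,PR}, and \cite{PR} explicitly takes Struwe's theory as its model.

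Continuing a flow of submanifolds is harder than continuing a flow of maps, because the domain degenerates along with the solution. There is no fixed function space in which to take a limit at the singular time. It is not even clear beforehand on which manifold the flow should restart.

\subsection{Scale-invariant energies in dimension four and higher}

Let $\bp:M\to\R^m$ be an immersion of a closed manifold, with second fundamental form $\bh$, mean curvature vector $\bH$, and $\bh_0:=\bh-\bH g$. In dimension four, the analogue of the Willmore energy is the conformal invariant
$$
\E_A\;:=\;\int_M\big(|\nabla\bH|^2-|\bH\cdot\bh|^2+7|\bH|^4\big)\dv
$$
of Guven \cite{Guv}, Graham--Reichert \cite{GR} and Zhang \cite{Zha}. It is unbounded below \cite{GR}. Bernard \cite{Ber} considers the larger family $\E_A+\E_0$, where the integrand of $\E_0$ is a quartic contraction of $\bh_0$, and derives conservation laws for the critical points.

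We work in any even dimension $n=2k\ge4$ and any codimension. Give $\nabla^j\bh$ the weight $j+1$. An {\it energy} will mean a positive multiple of
\be\label{defE}
\E(\bp)\;=\;\int_M\Big(\dfrac12|\nabla^{k-1}\bh|^2+Q\Big)\dv\:,
\ee
where $Q$ is a linear combination of complete contractions of total weight $n$, each with at least four factors $\nabla^j\bh$, $j\le k-1$. This is the class studied in \cite{Lan}, and it contains the Graham--Reichert energies of all even dimensions $n\ge4$. We call $\E$ {\it coercive} if there is $c>0$ such that
\be\label{coer}
\E(\bp)\;\ge\;c\,\N(\bp)\:,\qquad\text{where}\quad\N(\bp)\;:=\;\int\big(|\nabla^{k-1}\bh|^2+|\bh|^n\big)\dv\:,
\ee
for every complete immersion whose second fundamental form has compact support.

\begin{Prop}\label{examples}
In dimension four, $\E_A+\E_0$ is an energy. It is coercive whenever the integrand of $\E_0$ is at least $\beta|\bh_0|^4$ with $\beta>\frac1{12}$. In any even dimension and for any energy $\E$, the sum $\E+\beta\int|\bh|^n$ is coercive for large $\beta$.\hfill$\square$
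\end{Prop}

The static theory of these energies has advanced quickly. Weak critical points are analytic, by Bernard--Lan--Martino--Rivi\`ere \cite{BLMR} for $n=4$ and by Lan \cite{Lan} in general. Martino and Rivi\`ere \cite{MR} proved that immersions with $\N$ bounded subconverge weakly away from finitely many points.

Our subject is the evolution problem. A {\it flow} is a smooth family of immersions solving
\be\label{flow}
\partial_t\bp\;=\;-\bW\:,\qquad\bW\;=\;(-1)^{k+1}n\,\Delta_\perp^k\bH+\ldots\:,
\ee
where $\bW$ is the $L^2$-gradient of (\ref{defE}). The dots stand for contractions of weight $n+1$ with at least three factors. The equation has order
$$
p\;:=\;n+2\:.
$$
Mantegazza \cite{Man2} showed that the flow of $\int(1+|\nabla^l\vec n|^2)$ on hypersurfaces has no finite-time singularities when $l>n/2$; see \cite{EM} for higher codimension. His argument needs the energy to control $\bh$ in $L^q$ for some $q>n$. Conformal invariance forces the borderline case $l=n/2$, where this control is lost. We know of no earlier global result for large data in that case when $n\ge4$.

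\subsection{The flow through singularities}

We first need a way of comparing immersions of different manifolds that keeps their sheets apart. A {\it marked space} is a locally compact metric space $X$, with infinite distances allowed, together with a continuous map $\bp:X\to\R^m$ such that
\be\label{dist}
d(x,y)\;=\;\inf\big\{\operatorname{diam}\bp(\Gamma)\;:\;\Gamma\subset X\text{ compact and connected},\ x,y\in\Gamma\big\}\:.
\ee
This formula, Mazurkiewicz's distance, turns every immersion into a marked space. For compact marked spaces, $\dGH(X,X')$ is the infimum of those $\varepsilon$ for which some correspondence between $X$ and $X'$ changes both $\bp$ and $\min(d,1)$ by at most $\varepsilon$. Limits of spaces are understood in this sense.

An {\it isomorphism} is a homeomorphism commuting with the maps to $\R^m$. Two spaces are {\it equivalent} if they become isomorphic once a finite set is removed from each. For example, two sheets joined by a neck that has shrunk to a point are equivalent to the same two sheets taken separately.

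A {\it flow through singularities} consists of a locally finite set of times $0=T_0<T_1<\ldots$ and of flows of closed manifolds $M_j$ on the intervals $(T_j,T_{j+1})$. The last interval, if there is one, is unbounded. The $M_j$ may be disconnected or empty. We require the first flow to be smooth up to $t=0$, and for $j\ge1$:
\begin{itemize}
\item[(S1)] $\max|\bh|=o\big((t-T_j)^{-1/p}\big)$ as $t\downarrow T_j$;
\item[(S2)] some subsequential limit as $t\downarrow T_j$ is equivalent to some subsequential limit as $t\uparrow T_j$.
\end{itemize}
In the limit $t\uparrow T_j$, components whose volume tends to zero are discarded. Condition (S1) excludes reverse bubbling.

Finally, a {\it bubble} is a complete, connected, non-flat immersion $N\to\R^m$ with $\bW=\vec0$, $\N<\infty$, Euclidean volume growth, and all $\nabla^j\bh$ bounded. We will see that $N$ is a closed manifold $\hat N$ with finitely many points removed, possibly none. Our main result is the following.

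\begin{Th}\label{main}
Let $n\ge4$ be even, $m>n$, and let $\E$ be a coercive energy. Every smooth immersion $\bp_0$ of a closed $n$-manifold into $\R^m$ is the initial datum of a flow through singularities. This flow is unique, up to diffeomorphisms of the $M_j$ and up to inserting times across which it is smooth. There is $c_0=c_0(\E,m)>0$ such that:
\begin{itemize}
\item[(i)] The number of singular times is at most $\E(\bp_0)/c_0$. The energy is non-increasing, and the area measure in $\R^m$ is continuous in time.
\item[(ii)] At a singular time $T_j$, the manifold $M_{j-1}$ is recovered from $M_j\sqcup\hat N_1\sqcup\ldots\sqcup\hat N_b$ by connected sums, possibly of a component with itself. Here $N_1,\ldots,N_b$ are bubbles, $b\ge1$, and the energy drops by at least $b\,c_0$.
\item[(iii)] After the last singular time, each remaining component converges smoothly on compact sets to a bubble, along some sequence $t_i\to\infty$ and after translations and dilations.\hfill$\square$
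\end{itemize}
\end{Th}

The flow thus chooses its own changes of topology, and no surgery parameter enters the result. In this respect it resembles the three-dimensional Ricci flow through singularities \cite{BK}.

\begin{Co}\label{decomp}
For coercive $\E$, a connected closed manifold with an immersion $\bp$ into $\R^m$ is diffeomorphic to a connected sum of at most $\E(\bp)/c_0$ manifolds $\hat N$ and finitely many $S^{n-1}$-bundles over $S^1$.\hfill$\square$
\end{Co}

Theorem~\ref{main} rests on two results which need no coercivity. To state them, we describe the objects that occur at a singular time. A marked space is {\it $\delta$-flat at $(x,r)$} if $B_r(x)$ has compact closure and, for some $n$-plane $P$ through $\bp(x)$:
\begin{itemize}
\item[(F1)] the Hausdorff distance from $\bp(B_r(x))$ to $P\cap\B_r(\bp(x))$ is at most $\delta r$;
\item[(F2)] $d(y,z)\le|\bp(y)-\bp(z)|+\delta r$ for $y,z\in B_r(x)$;
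\item[(F3)] $\big|\mathcal H^n(\bp(B_r(x)))-\omega_nr^n\big|\le\delta\,\omega_nr^n$.
\end{itemize}
Fix a small constant $\delta_0=\delta_0(n)$. Suppose that $X$ is $\delta_0$-flat at all small scales, locally uniformly in $x$. By (F2), $\bp$ maps a neighbourhood of each point homeomorphically onto a relatively closed subset of a ball, which we call a {\it sheet}. We say that $X$ is a {\it weak immersion} if moreover its sheets, with multiplicity one, are curvature varifolds with $\bh\in L^n_{\rm loc}$. No parametrisation or smooth structure is part of the data.

\begin{Th}\label{limit}
Let $\E$ be any energy, and let $\bp_t$ be a flow of a closed manifold on $[0,T)$, with $T<\infty$ and $\sup_t\int|\bh|^n\dv<\infty$. Discard the components whose volume tends to zero. Then every sequence $t_i\uparrow T$ has a subsequence along which $\bp_{t_i}$ converges. All these limits are equivalent to one compact weak immersion $X$, which is unique up to isomorphism.\hfill$\square$
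\end{Th}

\begin{Th}\label{restart}
Let $\E$ be any energy and $X$ a compact weak immersion. There is a flow $\bp_t$ of a closed manifold on some interval $(0,\tau)$ such that
$$
\max|\bh|\;=\;o(t^{-1/p})\qquad\text{and}\qquad\dGH(\bp_t,X)\to0\qquad\text{as }\ t\downarrow0\:.
$$
Two such flows differ by a fixed diffeomorphism for as long as both exist.\hfill$\square$
\end{Th}

In particular, the flow of the Graham--Reichert energy continues uniquely past any singular time up to which the total curvature $\int|\bh|^n$ is bounded.

The main obstacle is that we have no local energy inequality. We cannot prevent a small bubble from moving quickly, so we cannot use smooth convergence outside a fixed finite set, as one does for harmonic maps. The area measures do converge, for an elementary reason (compare \cite{AJ}). A measure, however, does not determine how tangent sheets are joined. We show that the possible ways of joining them form a totally disconnected set, whereas the limits of the flow form a connected one. The loss of energy is then obtained without any analysis of necks, by minimising the energy over all small surgeries performed near the singular time.

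Several ingredients come from elsewhere. The compactness statement in Proposition~\ref{compact} is close to that of \cite{MR}, where the simple connectivity of $S^{n-1}$ is likewise used to exclude branch points. We prove it in the form that we need. Static blow-up limits go back to \cite{Str,KS1}. Starting a flow from a Reifenberg-flat set by smoothing it is the approach of Hershkovits \cite{Her} to mean curvature flow.

We do not construct a finite-time singularity here. Nor do we claim that $X$ is smooth outside a finite set, or that the limit in Theorem~\ref{main}(iii) is independent of the sequence.

\section{Proofs of the Theorems}

Notation, quoted results and the basic estimates are gathered in the Appendix. We measure the size of the curvature by
$$
\kappa\;:=\;\max_{0\le j\le n+1}|\nabla^j\bh|^{1/(j+1)}\:,
$$
which scales like an inverse length. Note that $|\bW|\le C\kappa^{p-1}$.

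\subsection{Small curvature implies flatness}

In a marked space, a continuum has the same diameter as its image. Hence the space is locally connected, so locally path connected, and (\ref{dist}) may be computed with paths. In particular, {\it a chain of points with steps less than $\varepsilon$ can be filled in to a path that stays within $\varepsilon$ of the chain.} We use this repeatedly. Together with the Hausdorff compactness of continua, it shows that (\ref{dist}) passes to limits of compact spaces. An open subset of a marked space is given its own distance (\ref{dist}), which agrees locally with the original one.

If (F2) holds with $\delta_0$ at $(x,r)$ for all $r\le r_0$, then letting $r\downarrow d(x,y)$ gives, for every $y$,
\be\label{gap}
\text{either}\quad d(x,y)\ge r_0\qquad\text{or}\quad(1-\delta_0)\,d(x,y)\le|\bp(x)-\bp(y)|\:.
\ee

\begin{Lm}\label{flat}
Let $X_i$ be weak immersions and $x_i\in X_i$, with $\bp(x_i)=0$.
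\begin{itemize}
\item[(i)] Suppose that $X_i$ is $\delta_0$-flat at $(y,r)$ for all $y\in B_1(x_i)$ and $r\le2$, and that $\int_{B_1(x_i)}|\bh|^n\to0$. Then a subsequence of the balls $B_{\delta_0}(x_i)$ converges to a flat disc.
\item[(ii)] Suppose that $R_i\to\infty$, that $B_{R_i}(x_i)$ has compact closure, and that $\int_{B_{R_i}(x_i)}|\bh|^n\to0$. Then a subsequence of the pointed spaces $(X_i,x_i)$ converges to a plane.
\end{itemize}
In both cases the measures converge, with multiplicity one.
\end{Lm}
\pf (i) By (\ref{gap}) and (F3), the sheet $\bp(B_1(x_i))\cap\B_{1/2}$ has area at most $(1+\delta_0)(1-\delta_0)^{-n}\omega_n2^{-n}$. By (V1), a subsequence converges to an integral varifold $V$ with $\bh=0$. The lower bound in (F3) shows that the sheets converge as sets to its support.

Identity (\ref{hutch}) now says that $V$ is invariant under $(y,P)\mapsto(y+v,P)$ for $v\in P$. Its support is therefore a union of affine $n$-discs crossing the whole of $\B_{1/2}$. Since $V$ is stationary and integral, its density is at least one on the support. For small $\delta_0$, the area bound leaves room for only one disc meeting $\B_{2\delta_0}$, and that disc has multiplicity one. By (\ref{gap}), a segment in the disc is approximated by chains in $X_i$ with steps tending to zero. Hence $d$ converges to the Euclidean distance.

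(ii) Assume first that, for some $c>0$, each $X_i$ is $\delta_0$-flat on $B_{R_i/2}(x_i)$ at all scales up to $c$. By (i), there is $c'>0$ such that all balls of radius $c'$ centred in $B_{R_i/4}(x_i)$ are asymptotically flat discs. Let $d^*\ge d$ be the infimum of the lengths of chains with steps less than $c'/2$. It agrees with $d$ at small distances, and its balls of any fixed radius about $x_i$ are uniformly totally bounded.

A subsequence of $(X_i,d^*,x_i)$ thus converges to a connected space in which $\bp$ maps each ball of radius $c'/4$ isometrically onto a flat disc. So $\bp$ is a covering of a single plane, and hence an isometry onto it. For large $i$, a continuum through $x_i$ whose image has diameter less than $R$ cannot reach the $d^*$-sphere of radius $R+1$. Thus $B_R(x_i)$ lies inside that sphere. Since $|\bp(x)-\bp(y)|\le d\le d^*$, the limit for $d$ is the same plane.

It remains to justify the assumption. Let $\rho(y)\le1$ be the supremum of those $r\le1$ such that $X_i$ is $\delta_0$-flat at $(y,s)$ for all $s\le r$. Suppose that $\rho(y_i)\to0$ with $y_i\in B_{R_i/2}(x_i)$, and set $L_i:=\rho(y_i)^{-1/2}$. Whenever some $y$ within distance $L_i\rho(y_i)$ of $y_i$ has $\rho(y)<\rho(y_i)/2$, replace $y_i$ by $y$, keeping $L_i$ fixed. The total displacement tends to zero. The process stops because $\rho$ is bounded below on compact sets.

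Rescale so that $\rho(y_i)=1$. The first case now applies at $y_i$, so the limit is a plane. Hence $X_i$ is $\delta_0$-flat at $(y_i,s)$ for $\frac12\le s\le2$ and large $i$, contradicting $\rho(y_i)=1$.\fin

Arguing by contradiction, we deduce that for each $\delta>0$ there is $\varepsilon(\delta)>0$ such that, whenever $B_r(x)$ has compact closure,
\be\label{epsreg}
\int_{B_r(x)}|\bh|^n\le\varepsilon(\delta)\qquad\Longrightarrow\qquad X\text{ is $\delta$-flat at $(x,s)$ for all }s\le\varepsilon(\delta)\,r\:.
\ee
In particular, a compact weak immersion is $\delta$-flat at small scales for every $\delta$. Its area measure $\mu$ therefore satisfies
\be\label{dens}
\#\,\bp^{-1}(z)\;=\;\lim_{r\to0}\dfrac{\mu(\B_r(z))}{\omega_nr^n}\qquad\text{for every }z\in\R^m\:.
\ee

\begin{Lm}\label{rigid}
Suppose that two compact marked spaces satisfy (F1) and (F2) with $\delta_0$ at all points and all small scales. If they are equivalent, they are isomorphic.
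\end{Lm}
\pf It suffices to show that such a space $X$ is the completion of $X\setminus F$ for any finite $F$. The complement of $F$ is dense by (F1), so we must check that paths can be diverted around a point $x$ at small cost.

Take the first and last points of a path at a small distance $s$ from $x$. By flatness at $(x,2s)$, their images lie within $C\delta_0s$ of a round $(n-1)$-sphere of radius $s$ centred at $\bp(x)$. Following an arc of this sphere, (F1) and (F2) provide a chain between the two points with steps at most $C\delta_0s$. Filling it in gives a path in $B_{2s}(x)\setminus\{x\}$.\fin

\subsection{The limit at a singular time: proof of Theorem~\ref{limit}}

\begin{Prop}\label{compact}
Let $\bp_i$ be closed immersions with $\N(\bp_i)\le\Lambda$, whose area measures converge narrowly to $\mu$. Components whose volume tends to zero have diameter tending to zero. Along a subsequence, the union of the other components converges to a compact marked space $Y$ with finite fibres. There is a compact weak immersion $X(Y)$, with area measure $\mu$, which is isomorphic to $Y$ over $\R^m\setminus Z$ for a set $Z$ of at most $C\Lambda$ points.
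\end{Prop}
\pf {\it Step 1: convergence.} By (\ref{area}), each component has $\N\ge1/C$, so there are at most $C\Lambda$ components. Let $\varepsilon:=\varepsilon(\delta_0/2)$. By (\ref{epsreg}), a ball of radius $r$ either carries $\int|\bh|^n>\varepsilon$ or has volume at least $cr^n$. A component of volume $V$ thus contains at most $\Lambda/\varepsilon+V/(cr^n)$ disjoint such balls.

This proves the assertion on diameters and gives uniform total boundedness. The components of non-vanishing volume stay in a bounded region, since the measures are tight. Gromov's compactness theorem yields $Y$.

We may assume that the volume measures and the measures $|\bh|^n\dv$ converge on $Y$. Let $S$ be the set of atoms of mass at least $\varepsilon$ of the second limit. Near a point of $Y\setminus S$, the approximating immersions are $\delta_0/2$-flat at all scales below a fixed one. By (V1), their sheets converge to integral curvature varifolds, which have multiplicity one by (F3). Hence $Y\setminus S$ is a weak immersion with $\int|\bh|^n\le\Lambda$.

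By (\ref{area}) we have $\mu(\B_r(z))\le C\Lambda r^n$. Each point of $Y\setminus S$ over $z$ contributes at least $1-\delta_0$ to the lower density of $\mu$ at $z$, so the fibres are finite. Set $Z:=\bp(S)$ and $X_0:=Y\setminus\bp^{-1}(Z)$, with its own distance (\ref{dist}). We define $X(Y)$ to be the completion of $X_0$, and study it near a point of $Z$, taken as the origin.

\medskip\noindent{\it Step 2: blow-ups away from the origin.} Dilate $X_0$ by $1/r_j$, where $r_j\to0$. Over compact subsets of $\R^m\setminus\{0\}$, the volume is bounded and $\int|\bh|^n\to0$. By (\ref{epsreg}) and Lemma~\ref{flat}(i), a subsequence converges there to a space which is proper over $\R^m\setminus\{0\}$ and is locally a flat disc. Each of its components covers $P\setminus\{0\}$ for some affine plane $P$. Since $n\ge3$, this covering is trivial.

Arguing by contradiction, we obtain two properties for all small $s$.
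\begin{itemize}
\item[(a)] A point with $|\bp|=s$ can be joined to a point with $|\bp|=2s$ by a path over $\B_{3s}\setminus\{0\}$.
\item[(b)] Suppose that a path over $\{s\le|y|\le3s\}$ has both ends over $\{|y|=3s\}$ and reaches $\{|y|\le2s\}$. Then its ends can be joined over $\{2s<|y|<4s\}$.
\end{itemize}
Indeed, (a) is clear in a plane. In (b), the two ends converge into the same component. Its plane meets $\overline{\B}_2$, so it cuts $\partial\B_3$ in a connected sphere.

A path in $X_0$ stays away from the origin, so we may apply (b) successively at the scales $2^{-l}s,\ldots,s/2,s$. This gives:
\begin{itemize}
\item[(c)] A path in $X_0$ whose ends have $|\bp|\ge4s$ can be modified over $\B_{4s}$ so as to avoid $\B_{2s}$.
\end{itemize}

\noindent{\it Step 3: the completion is flat.} By (a), every point with $|\bp|<s$ is within distance $Cs$ of a point with $s\le|\bp|\le2s$. Hence $X(Y)$ is compact.

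Consider a blow-up of $X(Y)$ at scales $r_j\to0$ and at points $x_j$ with $\bp(x_j)\to0$. If $|\bp(x_j)|/r_j\to\infty$, it is a plane by Lemma~\ref{flat}(ii). Otherwise, we may assume that $x_j$ stays at bounded rescaled distance from one of the components found in Step 2. By (c), all other components are at a distance tending to infinity. In the rescaled picture, the part over $\B_s$ has volume $O(s^n)$ and lies within distance $Cs$ of the rest. So the blow-up is again one plane with multiplicity one.

It follows that $X(Y)$ is $\delta_0$-flat at all small scales. By (\ref{gap}), only finitely many points were added. Identity (\ref{hutch}) extends across them, since cutting off a test function on $\B_r$ produces an error $O(r^{n-1})$.\fin

By Lemma~\ref{rigid}, $X(Y)$ depends only on the equivalence class of $Y$. The next statement shows that sheets cannot be rejoined while the measure stays fixed.

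\begin{Prop}\label{track}
Let $\bp_{i,s}$, $s\in[0,1]$, be continuous families of closed immersions with $\N\le\Lambda$ and with the volumes of all components bounded below. Suppose that their area measures converge narrowly to $\mu$, uniformly in $s$. If $\bp_{i,0}\to Y^0$ and $\bp_{i,1}\to Y^1$, then $X(Y^0)$ and $X(Y^1)$ are isomorphic.
\end{Prop}
\pf By Proposition~\ref{compact}, a subsequence of the curves $s\mapsto\bp_{i,s}$ converges in the Hausdorff sense to a compact connected set $\Omega$ of marked spaces. It contains $Y^0$ and $Y^1$. Put $\mathcal K:=\{X(Y):Y\in\Omega\}$.

\medskip\noindent{\it Step 1: $\mathcal K$ is uniformly flat.} All members of $\mathcal K$ have area measure $\mu$. By (V2), on any sheet of any member, $|\bh|$ agrees almost everywhere with one fixed function $f\in L^n(\mu)$. Therefore
$$
\int_{B_r(x)}|\bh|^n\;\le\;\int_{\B_r(\bp(x))}f^n\,d\mu\:,
$$
and the right-hand side tends to zero with $r$, uniformly. By (\ref{epsreg}), there is $r_0\in(0,1)$ such that all members of $\mathcal K$ are $\delta_0/2$-flat at all scales up to $r_0$.

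\medskip\noindent{\it Step 2: $\mathcal K$ is compact and connected.} We check that $Y\mapsto X(Y)$ is continuous on $\Omega$. Let $Y_j\to Y$. By Step 1, a subsequence of $X(Y_j)$ converges to a space $X'$ satisfying (F1) and (F2). We may also assume that the exceptional sets $Z_j$ converge to a finite set $Z'$.

Outside any neighbourhood of $Z'$, the spaces $Y_j$ and $X(Y_j)$ coincide for large $j$ and have the same small distances. So $Y$ and $X'$ are isomorphic over $\R^m\setminus Z'$. Their fibres are finite, so they are equivalent. Lemma~\ref{rigid} gives $X'=X(Y)$.

\medskip\noindent{\it Step 3: transport of finitely many fibres.} Let $F\subset\R^m$ be finite and $a:=r_0/100$. By (\ref{dens}), the number of points over $z$ is the same for all members of $\mathcal K$. By (\ref{gap}), these points are $r_0$-separated.

We claim that there is $\varepsilon\in(0,a)$ with the following property: in every $X\in\mathcal K$, a point $x$ with $|\bp(x)-z|\le\varepsilon$, $z\in F$, lies within distance $a$ of $\bp^{-1}(z)$. If not, a limit of counterexamples would be a member of $\mathcal K$ with too many points over $z$.

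An $\varepsilon$-correspondence between two members of $\mathcal K$ thus induces a map between their fibres over each $z\in F$. It changes $\min(d,1)$ by at most $3a$, so it is injective, and hence bijective. If $|\bp(x)-\bp(y)|<r_0/4$, then (\ref{gap}) gives
\be\label{alt}
d(x,y)<r_0/3\qquad\text{or}\qquad d(x,y)\ge r_0\:,
\ee
and the bijection preserves this alternative. As $\mathcal K$ is connected, $X(Y^0)$ and $X(Y^1)$ are joined by a finite chain of $\varepsilon$-correspondences. Composing, we obtain a bijection between their fibres over $F$ which still preserves (\ref{alt}).

\medskip\noindent{\it Step 4: conclusion.} Let $F$ increase to a countable set whose preimage is dense in both spaces. The fibres are finite, so a diagonal argument gives a bijection between the two preimages which commutes with $\bp$ and preserves (\ref{alt}). By (\ref{gap}), this bijection and its inverse at most double any distance less than $r_0/4$. It therefore extends to an isomorphism.\fin

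\noindent{\bf Proof of Theorem~\ref{limit}.} The energy decreases, so (\ref{garding}) bounds $\N(\bp_t)$. By Lemma~\ref{holder}, the area measure of each component converges narrowly as $t\uparrow T$. Proposition~\ref{compact} provides subsequential limits, each equivalent to a compact weak immersion. Given two convergent sequences of times $t_i$ and $t_i'$, apply Proposition~\ref{track} to the flow between $t_i$ and $t_i'$. Uniqueness of $X$ follows from Lemma~\ref{rigid}.\fin

\subsection{The flow out of a weak immersion: proof of Theorem~\ref{restart}}

In this subsection we write $\rho:=t^{1/p}$. Suppose that a flow satisfies $\kappa\le\eta/\rho$ on $(0,t]$, with $\eta\le1$. Integrating (\ref{flow}) and using (\ref{dist}), we find
\be\label{displ}
|\bp_t-\bp_s|+|d_t-d_s|\;\le\;C\eta\,t^{1/p}\qquad\text{for }0<s\le t\:,
\ee
on each component. Uniqueness will follow because the power $t^{1/p}$ outweighs the growth $t^{C\eta}$ permitted by the linearised equation.

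\begin{Lm}\label{gronwall}
There is $\eta_0>0$ with the following property. Let $\bp_t$, $0<t\le\tau$, be either a flow of a closed manifold with bounded volume or a static plane. Let $\bu$ be a normal field such that $\bp_t+\bu$ is a flow up to reparametrisation. If
$$
|\nabla^j\bh|\le\eta_0\,\rho^{-1-j}\qquad\text{and}\qquad|\nabla^j\bu|\le\eta_0\,\rho^{1-j}\qquad\text{for }0\le j\le2p\:,
$$
then $\bu=\vec0$.
\end{Lm}
\pf Let $\pi_u$ and $\bW_u$ be the normal projection and the gradient for $\bp_t+\bu$. Let $D_t\bu$ be the part of $\partial_t\bu$ normal to $\bp_t$. The equation reads
$$
\pi_u\big(-\bW+D_t\bu+(\bu\cdot\nabla^i\bW)\nabla_i\bp\big)\;=\;-\bW_u\:.
$$
For small $\eta_0$, $\pi_u$ is an isomorphism between the two normal spaces. So $D_t\bu$ is a smooth, scale-covariant function of $\bh,\ldots,\nabla^{p-1}\bh$ and $\bu,\ldots,\nabla^p\bu$. This function vanishes when the jet of $\bu$ does, and its linear part over a plane is $-(-\Delta)^{k+1}\bu$. Taylor's formula gives
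$$
D_t\bu+(-\Delta_\perp)^{k+1}\bu\;=\;\sum_{j=0}^pA_j*\nabla^j\bu\:,\qquad|\nabla^lA_j|\le C\eta_0\,\rho^{\,j-p-l}\quad\text{for }l\le k+1\:.
$$
Multiply by $\bu$, and integrate by parts until no factor $\bu$ carries more than $k+1=p/2$ derivatives. Commuting derivatives and differentiating the volume form produce errors of the same type. In the closed case, we obtain in $L^2$ norms
$$
\dfrac d{dt}\|\bu\|^2+2\|\nabla^{k+1}\bu\|^2\;\le\;C\eta_0\sum_{j=0}^{k+1}\rho^{2j-p}\|\nabla^j\bu\|^2\;\le\;C'\eta_0\Big(\|\nabla^{k+1}\bu\|^2+\dfrac1t\|\bu\|^2\Big)\:.
$$
The last step uses $\|\nabla^j\bu\|^2\le C\|\nabla^{j-1}\bu\|\,\|\nabla^{j+1}\bu\|$. If $C'\eta_0\le1/p$, then $t^{-1/p}\|\bu\|^2$ is non-increasing. It tends to zero as $t\downarrow0$, since $\|\bu\|^2\le Ct^{2/p}$. Hence $\bu=\vec0$.

Over a plane, use the weight $\exp(-\sqrt{1+|y|^2})$ in all the norms. Its derivatives only add a term $C\|\bu\|^2$ after interpolation, and the same argument applies to $e^{-Ct}t^{-1/p}\|\bu\|^2$.\fin

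\noindent{\bf Proof of uniqueness.} Let $\bp_t:M\to\R^m$ be as in the theorem. We first note that
\be\label{allder}
|\nabla^j\bh|\;=\;o(\rho^{-1-j})\qquad\text{for every }j\:.
\ee
Suppose that $t_i^{1/p}\max\kappa(t_i)\ge\eta$ with $t_i\to0$. Lemma~\ref{blow} on $[t_i/2,t_i]$ would give a limit with $\bh=0$ and with $\kappa=1$ at a point, which is absurd. So $\kappa=o(1/\rho)$, and Lemma~\ref{schauder} together with interpolation gives (\ref{allder}).

By (\ref{displ}), $\bp_t$ and $d_t$ converge uniformly as $t\downarrow0$. We get a surjection $q:M\to X$ which changes $\bp_t$ and $d_t$ by $o(\rho)$. By (F3), $X$ is covered by $C\rho^{-n}$ balls of radius $\rho$. By (\ref{allder}), every $d_t$-ball of radius $10\rho$ is an almost flat graph. Hence $\bp_t$ has bounded volume.

Let $\bp_t':M'\to\R^m$ be a second such flow, with surjection $q'$. For $x\in M$, choose $x'$ with $q'(x')=q(x)$. The graphs of radius $10\rho$ about $x$ and $x'$ are $o(\rho)$-close. So the normal space of $\bp_t$ at $x$ meets the second graph in exactly one point $\psi_t(x)$, at distance $o(\rho)$ from $x'$. Two choices of $x'$ are $o(\rho)$-close for $d_t'$, so they give the same point. By the implicit function theorem, $\psi_t$ is a local diffeomorphism depending smoothly on $t$.

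If $\psi_t(x)=\psi_t(y)$, then $d_t(x,y)=o(\rho)$, so $x$ and $y$ lie in one graph and $x=y$. The image of $\psi_t$ meets every component. Thus $\psi_t$ is a diffeomorphism, and
$$
\bp'_t\circ\psi_t\;=\;\bp_t+\bu\:,\qquad\bu\text{ normal}\:,\qquad|\nabla^j\bu|=o(\rho^{1-j})\:.
$$
Lemma~\ref{gronwall} gives $\bu=\vec0$ for small $t$. Both flows move in the normal direction, so $\psi_t$ is independent of $t$. Uniqueness for smooth data extends the identity to later times.\fin

\noindent{\bf Proof of existence.} {\it Step 1: smoothing.} For small $\sigma$, we construct a closed immersion $\bP^\sigma$ with
\be\label{smooth}
\dGH(\bP^\sigma,X)=o(\sigma)\qquad\text{and}\qquad|\nabla^j\bh|=o(\sigma^{-1-j})\quad\text{for every }j\:.
\ee
Let $\varphi$ be a smooth radial function, positive on $\B_1$ and zero outside. Take a maximal $\sigma/100$-separated set $\{x_a\}\subset X$. For $y\in\B_{\sigma/4}(\bp(x_a))$, give $B_{2\sigma}(x_a)$ the probability measure with density proportional to $\varphi((y-\bp)/\sigma)$. Let $c_a(y)$ be the mean of $\bp$. Let $\Pi_a(y)$ be the spectral projection of its covariance matrix for the $m-n$ smallest eigenvalues.

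By Lemma~\ref{flat}(ii), at scale $\sigma$ the space $X$ and its measure are close to a plane $P_a$, uniformly in $a$. After rescaling, $c_a$ is therefore $C^\infty$-close to the projection onto $P_a$, and $\Pi_a$ is $C^\infty$-close to the constant normal projection. Hence
$$
\Sigma_a\;:=\;\big\{y\in\B_{\sigma/4}(\bp(x_a))\;:\;\Pi_a(y)\big(y-c_a(y)\big)=0\big\}
$$
is a graph over $P_a$ whose scaled $C^j$ norms are all $o(1)$.

If the balls of $a$ and $b$ overlap, (\ref{gap}) shows that either $d(x_a,x_b)<\frac23\sigma$ or $d(x_a,x_b)\ge r_0$. In the first case the defining functions agree on the overlap, again by (\ref{gap}), and we glue $\Sigma_a$ to $\Sigma_b$ there. The same alternative makes this gluing transitive. Every point of $\Sigma_a$ is identified with a point in the central half of some $\Sigma_b$, so the result is a closed manifold.

Relate $y\in\Sigma_a$ to those points of $B_\sigma(x_a)$ whose images are $o(\sigma)$-close to $y$. This correspondence takes fine chains to chains with steps $o(\sigma)$, in both directions. It therefore changes (\ref{dist}) by $o(\sigma)$, which proves (\ref{smooth}).

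\medskip\noindent{\it Step 2: a uniform estimate.} Let $\bP^\sigma_t$ be the maximal flow from $\bP^\sigma$. We claim that for each small $\eta$ there is $\tau>0$ such that
\be\label{boot}
\kappa\;<\;\eta\,(t+\sigma^p)^{-1/p}\qquad\text{for }t\le\tau\text{ and }\sigma\le\tau\:,
\ee
as long as the flow exists. Otherwise, equality is first reached at times $t_i\to0$ and points $x_i$, with $\sigma_i\to0$. Rescale about $x_i$ so that $t_i+\sigma_i^p=1$, and assume that $t_i\to\theta\in[0,1]$.

If $\theta=0$, then $\sigma_i\to1$, and (\ref{smooth}) and Lemma~\ref{schauder} bound all derivatives up to the initial time. Then $\kappa(x_i,t_i)\to0$, which is false. So $\theta>0$. A subsequence converges to a complete connected flow on $(0,\theta]$, with $\kappa\le\eta/\rho$, and with $\kappa=\eta$ at some point at time $\theta$.

By (\ref{smooth}) and Lemma~\ref{flat}(ii), the rescaled initial data converge to a plane $P$. By (\ref{displ}), the limit flow lies within $C\eta\rho$ of $P$ at time $t$. Its curvature is at most $\eta/\rho$, so its tangent planes are close to $P$. Its projection to $P$ is then a covering, and it is an entire graph. For small $\eta$, Lemma~\ref{schauder} and interpolation verify the hypotheses of Lemma~\ref{gronwall}. The limit is thus $P$ itself, contradicting $\kappa=\eta$.

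\medskip\noindent{\it Step 3: the limit.} By (\ref{boot}) and Lemma~\ref{schauder}, the flows exist on a common interval $[0,\tau]$. At positive times, their volumes are bounded by the covering argument used above. By (P2), a subsequence converges smoothly on $(0,\tau]$ as $\sigma\to0$. Since $\eta$ is arbitrary in (\ref{boot}), the limit has $\kappa=o(1/\rho)$. It converges to $X$ by (\ref{displ}) and (\ref{smooth}).\fin

\subsection{Bubbles and loss of energy: proofs of Theorem~\ref{main} and Corollary~\ref{decomp}}

From now on $\E$ is coercive. A {\it surgery} removes a compact connected domain $\Omega$ whose boundary is a possibly empty union of spheres, glues a disc to each sphere, and extends the immersion over these discs. Its {\it size} is the diameter of the image of $\Omega$ and the discs together.

\begin{Lm}\label{surgery}
A bubble $N$ is diffeomorphic to a closed manifold $\hat N$ with finitely many points removed. There is $c_0=c_0(\E,m)>0$ with the following property. Suppose that closed immersions $\bp_i$, translated and dilated by $1/\lambda_i$, converge smoothly on compact sets to $N$. Then for large $i$, there is a surgery on $\bp_i$ of size $O(\lambda_i)$ which lowers the energy by at least $c_0$. Capping off the removed domain gives $\hat N$.
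\end{Lm}
\pf Scale $N$ so that $\kappa\le2$, with $\kappa=1$ at some point. Lemma~\ref{schauder} gives universal bounds on all derivatives. By compactness, $\int_N|\bh|^n\ge\varepsilon_1$ for some $\varepsilon_1(\E,m)>0$. Set $c_0:=c\,\varepsilon_1/2$, with $c$ as in (\ref{coer}). If $N$ is compact, it corresponds to a whole component, which we remove. Assume that it is not compact. Bounded curvature and the volume growth make $N$ proper.

We claim that $\kappa|\bp|\to0$ at infinity. Suppose that $\kappa(x_j)|\bp(x_j)|\ge\eta$ with $x_j\to\infty$. On the geodesic ball of radius $|\bp(x_j)|/2$ about $x_j$, maximise the product of $\kappa$ and the distance to the boundary. Rescale so that $\kappa=1$ at the maximum point. Then $\kappa\le2$ on a ball of radius $\eta/4$, on which $\int|\bh|^n\to0$. This contradicts the local form of Lemma~\ref{schauder}. The same lemma now gives $|\nabla^j\bh|=o(|\bp|^{-1-j})$ for all $j$.

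In particular, $\nabla^2|\bp|^2=2g+2\bh\cdot\bp$ is positive outside a compact set. A critical point of $|\bp|^2$ at a high level would thus create a new component of the sublevel sets, and this component could never merge with another. As $N$ is connected, there is no such critical point.

Every blow-down of $N$ subconverges smoothly over $\R^m\setminus\{0\}$ to a finite union of coverings of sets $P\setminus\{0\}$, with $P$ a plane. The coverings are trivial because $n\ge3$. The planes contain the origin, for otherwise $|\bp|^2$ would have a distant local minimum. So for large $R$, the part of $N$ at distance comparable to $R$ consists of finitely many graphs $u$ over annuli $\{R/2<|y|<4R\}$, and
$$
R^{\,j-1}|\partial^ju|\to0\qquad\text{as }R\to\infty\:,\quad\text{for every }j\:.
$$
Let $\Omega$ be the compact domain bounded by the spheres $\{|y|=2R\}$ in these graphs. Its complement is a union of collars, so capping off $\Omega$ gives the manifold $\hat N$.

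Let $\chi$ be a cut-off at scale $R$, equal to $0$ for $|y|\le R$ and to $1$ for $|y|\ge3R/2$. Replace each $u$ by $(1-\chi)u$ and continue outwards by the plane. This gives a complete immersion with $\bh$ compactly supported. By (\ref{coer}), the energy carried by $\Omega$ is at least $c\,\varepsilon_1-o(1)$. On the other hand, the graphs of $\chi u$, continued inwards by the plane, are discs of energy $o(1)$. Replacing $\Omega$ by these discs lowers the energy by more than $c_0$ once $R$ is large. Fix such an $R$. By smooth convergence, the same construction applies to $\bp_i$ for large $i$.\fin

We call a surgery {\it admissible} if it lowers the energy by at least $c_0$ and its capped-off domain is some $\hat N$. It is undone topologically by connected sums with $\hat N$, one for each boundary sphere.

\begin{Prop}\label{drop}
Let $\bp_t$ be a flow of a closed manifold $M$ with finite maximal time $T$, and let $X$ be given by Theorem~\ref{limit}. Let $\bp'_s:M'\to\R^m$ be the flow out of $X$. Then $M'$ is obtained from $M$ by $b\ge1$ admissible surgeries, and
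$$
\E(\bp'_s)\;\le\;\lim_{t\uparrow T}\E(\bp_t)-b\,c_0\qquad\text{for }s>0\:.
$$
The area measures have the same limit as $t\uparrow T$ and as $s\downarrow0$.
\end{Prop}
\pf Consider all ways of starting from some $\bp_t$ with $t>T-\varepsilon$, and alternating admissible surgeries of size less than $\varepsilon$ with flows of total duration less than $\varepsilon$. Let $\mathcal S_\varepsilon$ be the set of resulting immersions. By (\ref{coer}), both $\N$ and the number of surgeries are uniformly bounded. Define
$$
E_*\;:=\;\lim_{\varepsilon\downarrow0}\ \inf_{\mathcal S_\varepsilon}\E\:.
$$
By Lemma~\ref{schauder}, $\kappa$ is unbounded as $t\uparrow T$. So there are $t_i<t_i'<T$ with $t_i\to T$ and $(t_i'-t_i)^{1/p}\max\kappa(t_i')\ge1$. The energy dissipated on $[t_i,t_i']$ tends to zero. Lemmas~\ref{blow} and~\ref{surgery} then show that $E_*\le\lim\E(\bp_t)-c_0$.

Choose $\bP_i\in\mathcal S_{1/i}$ with $\E(\bP_i)\to E_*$. Along a subsequence, each $\bP_i$ involves the same number $b$ of surgeries. Then $b\ge1$, and $E_*\le\lim\E(\bp_t)-b\,c_0$. Let $\bP_{i,s}$ be the maximal flow from $\bP_i$.

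\medskip\noindent{\it Step 1: no further bubble forms.} We claim that for each $\eta>0$ there is $\tau>0$ such that, for all large $i$,
\be\label{nobub}
\kappa\;\le\;\eta\,s^{-1/p}\qquad\text{on }\bP_{i,s}\:,\quad0<s\le\tau\:,
\ee
as long as the flow exists. Suppose that this fails at times $s_i\to0$, along a subsequence. Since $\bP_{i,s_i}\in\mathcal S_{1/i+s_i}$, its energy is at least $E_*-o(1)$. The energy dissipated on $[0,s_i]$ therefore tends to zero.

Lemma~\ref{blow} produces a bubble at a scale $O(s_i^{1/p})$, and Lemma~\ref{surgery} removes it. We obtain members of $\mathcal S_{\varepsilon_i}$, with $\varepsilon_i\to0$, whose energy is at most $E_*-c_0+o(1)$. This contradicts the definition of $E_*$. So (\ref{nobub}) holds, and the flows exist on a common interval.

\medskip\noindent{\it Step 2: the limit flow.} By Lemma~\ref{holder} and (\ref{area}), the area measure changes by $o(1)$ over the whole construction of $\bP_i$. It therefore converges throughout to the area measure of $X$.

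No component of $\bP_i$ has volume tending to zero. Indeed, by Lemma~\ref{holder} its volume at time $s$ would be at most $o(1)+Cs^{n/p}$. But (\ref{nobub}) forces it to be at least $c\,\eta^{-n}s^{n/p}$, which is impossible for small $\eta$.

Along a subsequence, $\bP_i$ thus converges to a marked space $Y$. By (P2), $\bP_{i,s}$ converges smoothly for $s>0$ to a flow $\bP_s$ on the same manifold, with $\E(\bP_s)\le E_*$. By (\ref{nobub}) and (\ref{displ}),
$$
\max\kappa(\bP_s)=o(s^{-1/p})\qquad\text{and}\qquad\dGH(\bP_s,Y)=o(s^{1/p})\:.
$$
Taking $s=r^p$, we see that $Y$ satisfies (F1) and (F2) at all small scales $r$.

\medskip\noindent{\it Step 3: identification.} Pass to a subsequence along which the immersions just before and just after each surgery converge, vanishing components being discarded. Along each intermediate flow, the equivalence class of the limit is unchanged, by Proposition~\ref{track}. A surgery only alters the immersion over a ball of radius tending to zero, and discarded components shrink to points. As the fibres are finite, neither changes the equivalence class.

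Hence $Y$ is equivalent to $X$, and so isomorphic to it by Lemma~\ref{rigid}. The uniqueness in Theorem~\ref{restart} gives $\bP_s=\bp_s'$. The assertion on the area measures follows from Lemma~\ref{holder}.\fin

\noindent{\bf Proof of Theorem~\ref{main}.} Run the smooth flow from $\bp_0$. At a finite maximal time, (\ref{coer}) allows us to apply Theorem~\ref{limit}, and we restart by Theorem~\ref{restart}. Conditions (S1) and (S2) hold. By Proposition~\ref{drop}, each restart costs at least $c_0$ of a non-negative energy. This proves existence, (i) and (ii).

For uniqueness, consider any flow through singularities and a time $T_j$. Condition (S1) implies (\ref{allder}) and (\ref{displ}). So the limit as $t\downarrow T_j$ exists, and it satisfies (F1) and (F2), as in Step 2 above. By (S2), Theorem~\ref{limit} and Lemma~\ref{rigid}, this limit is the weak immersion $X$ determined by the flow before $T_j$. By Theorem~\ref{restart}, the flow after $T_j$ is determined too. If $T_j$ is not a singular time, it is the smooth continuation. Uniqueness follows by induction on $j$.

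For (iii), take a component after the last singular time. By Lemma~\ref{holder}, its volume is $O(t^{n/p})$. A closed immersion has volume at least $c\,(\max\kappa)^{-n}$, so $t^{1/p}\max\kappa$ is bounded below as $t\to\infty$. The energy dissipated on $[t,2t]$ tends to zero, and Lemma~\ref{blow} gives a bubble.\fin

\noindent{\bf Proof of Corollary~\ref{decomp}.} We have seen that the smooth flow of any non-empty closed manifold produces a bubble, in finite or in infinite time. Lemma~\ref{surgery} then provides an admissible surgery. Repeat this with the resulting immersion. After at most $\E(\bp)/c_0$ steps the manifold is empty. Undoing the surgeries gives the decomposition, and each connected sum of a component with itself contributes an $S^{n-1}$-bundle over $S^1$.\fin

\appendix
\section{Appendix}
\renewcommand{\theLm}{A.\arabic{Lm}}

\subsection{Notational conventions and quoted results}

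The symbol $\nabla$ combines the Levi-Civita and normal connections, $\Delta_\perp$ is the associated Laplacian, and $\bH=\frac1n\operatorname{tr}_g\bh$. Balls in a marked space are written $B_r(x)$, and balls in $\R^m$ are written $\B_r(z)$. The unit $n$-ball has volume $\omega_n$. Multiplying the energy by a positive constant only rescales time, so we use the normalisation (\ref{defE}).

On a weak immersion, integrals are taken with respect to $\mathcal H^n$ on the sheets. The {\it area measure} is the image of this measure in $\R^m$. Narrow convergence means convergence against bounded continuous functions.

Following Hutchinson \cite{Hut}, an integral varifold $V$ in an open subset of $\R^m$ is a {\it curvature varifold} if there is a locally integrable tensor $A$ such that
\be\label{hutch}
\int\Big(P_{ab}\,\dfrac{\partial\varphi}{\partial y_b}+A_{abc}\,\dfrac{\partial\varphi}{\partial P_{bc}}+A_{bab}\,\varphi\Big)\,dV(y,P)\;=\;0
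\ee
for all $C^1$ functions $\varphi(y,P)$ with compact support in $y$. Here planes are identified with orthogonal projections. The tensors $A$ and $\bh$ determine each other linearly. We use the following known facts.
\begin{itemize}
\item[(V1)] A sequence of curvature varifolds with bounded mass and bounded $\int|\bh|^n$ subconverges to a curvature varifold, and $\int|\bh|^n$ is lower semicontinuous \cite{Hut}.
\item[(V2)] A curvature varifold is covered, up to a null set, by countably many $C^2$ submanifolds whose second fundamental forms agree with its own almost everywhere (\cite[Theorem 5.4]{Man1} and \cite{Men}). Hence two curvature varifolds have the same $\bh$ almost everywhere on the intersection of the sets carrying them.
\item[(P1)] For a smooth closed initial immersion, (\ref{flow}) has a unique smooth solution for a short time. Written for normal graphs, it is a quasilinear parabolic system with scalar principal symbol; see \cite{MM,EM}.
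\item[(P2)] Complete pointed immersions, with bounded base points and uniform bounds on every $\nabla^j\bh$, subconverge smoothly on compact sets up to diffeomorphisms. If they are closed, with bounded volume and bounded image, the convergence is global; see \cite{Bre}. For flows, one fixes the diffeomorphisms at one time and uses the equation at the others.
\end{itemize}

\subsection{Integral estimates: proof of Proposition~\ref{examples}}

\begin{Lm}
For a complete immersion with $\bh$ compactly supported,
\be\label{garding}
|\E|\le C\,\N\qquad\text{and}\qquad\N\;\le\;4\,\E+C\int|\bh|^n\dv\:.
\ee
For a closed immersion with area measure $\mu$,
\be\label{area}
\mu(\B_r(z))\;\le\;C\,\N\,r^n\qquad\text{for all }z\in\R^m\text{ and }r>0\:.
\ee
\end{Lm}
\pf Let $a_j$ be the norm of $\nabla^j\bh$ in $L^{n/(j+1)}$. Hamilton's interpolation inequality \cite[Section 12]{Ham}, whose constant is independent of the metric, gives $a_j^2\le Ca_{j-1}a_{j+1}$ for $1\le j\le k-2$. Therefore
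$$
a_j\;\le\;C\,a_0^{1-j/(k-1)}\,a_{k-1}^{\,j/(k-1)}\:.
$$
Apply H\"older's inequality to a term of $Q$ with $l\ge4$ factors. The resulting power of $a_{k-1}$ is $(n-l)/(k-1)<2$. Young's inequality then gives $\int|Q|\le\frac14a_{k-1}^2+Ca_0^n$, and (\ref{garding}) follows.

The volume bound comes from a Hardy inequality, as in \cite{MR}. Put $\vec y:=\bp-z$ and let $0<\alpha<n$. The tangential divergence of $|\vec y|^{-\alpha}\vec y$ is at least $(n-\alpha)|\vec y|^{-\alpha}$. For a tensor $U$, the first variation formula for the field $|U|^2|\vec y|^{-\alpha}\vec y$ and the Cauchy--Schwarz inequality give
$$
\int|U|^2|\vec y|^{-\alpha}\;\le\;C\int\big(|\nabla U|^2+|\bh|^2|U|^2\big)|\vec y|^{2-\alpha}\:.
$$
Start with $U=\bh$ and $\alpha=n-2$, and iterate $k-1$ times. The final integrands have weight $n$ and involve at most $k-1$ derivatives of $\bh$. Hence $\int|\bh|^2|\vec y|^{2-n}\le C\N$.

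The first variation formula for the field $\max(|\vec y|,r)^{-n}\vec y$ reads
$$
\dfrac{\mu(\B_r(z))}{r^n}+\int_{|\vec y|>r}\dfrac{|\vec y^{\,\perp}|^2}{|\vec y|^{n+2}}\;=\;-\int\dfrac{\bH\cdot\vec y^{\,\perp}}{\max(|\vec y|,r)^n}
$$
for almost every $r$. Young's inequality now yields $r^{-n}\mu(\B_r(z))\le\int|\bH|^2|\vec y|^{2-n}$, which proves (\ref{area}).\fin

\noindent{\bf Proof of Proposition~\ref{examples}.} The last assertion follows from (\ref{garding}). In dimension four, Simons' identity shows that $|\nabla\bh|^2-16|\nabla\bH|^2$ is a divergence plus a quartic contraction of $\bh$; see \cite[Section 2.1]{Ber}. So $\E_A+\E_0$ is an energy. Since $|\bH\cdot\bh|^2=|\bH\cdot\bh_0|^2+4|\bH|^4$, its integrand is at least
$$
|\nabla\bH|^2+3|\bH|^4-|\bH|^2|\bh_0|^2+\beta|\bh_0|^4\:.
$$
For $\beta>\frac1{12}$, this is at least $|\nabla\bH|^2+c|\bh|^4$. Simons' identity then bounds $\int|\nabla\bh|^2$ as well.\fin

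\begin{Lm}\label{holder}
Along a closed flow with $\N\le\Lambda$, the volume $V$ satisfies
$$
\big|V(t)^{p/2n}-V(s)^{p/2n}\big|\;\le\;C(\Lambda)\,|t-s|^{1/2}\:.
$$
If also $V\le\Lambda$, then $\big|\int\varphi\,d\mu_t-\int\varphi\,d\mu_s\big|\le C(\Lambda)\|\varphi\|_{C^1}|t-s|^{1/2}$ for every $\varphi$ that is bounded in $C^1(\R^m)$.
\end{Lm}
\pf We have $\frac d{dt}\E=-\|\bW\|_{L^2}^2$, so $\int\|\bW\|^2_{L^2}\,dt\le C\Lambda$ by (\ref{garding}). Moreover,
$$
\dfrac d{dt}\int\varphi\,d\mu_t\;=\;\int\big(n\varphi\,\bH-D\varphi\big)\cdot\bW\dv\qquad\text{and}\qquad\|\bH\|_{L^2}\le C\Lambda^{1/n}\,V^{\frac12-\frac1n}\:.
$$
Both estimates follow from the Cauchy--Schwarz inequality. For the first, take $\varphi=1$ and note that $\frac12+\frac1n=\frac p{2n}$.\fin

\subsection{Higher derivatives and blow-up limits}

\begin{Lm}\label{schauder}
Suppose that a complete flow has $\kappa\le2$ on $[0,\tau]$. Then $|\nabla^j\bh|\le C(j,\tau)$ on $[\tau/2,\tau]$. If every $\nabla^j\bh$ is bounded initially, there are bounds on all of $[0,\tau]$, uniformly for $\tau\le1$. If $\bW=\vec0$ and $\kappa\le2$ on a relatively compact geodesic ball of radius $r$, then $|\nabla^j\bh|\le C(j,r)$ on the concentric ball of half the radius. A closed flow extends past any finite time up to which $\kappa$ is bounded.
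\end{Lm}
\pf The velocity and its first derivatives are bounded. For a uniform time, a ball of uniform radius therefore remains the graph of a function $u$ over a fixed plane, with $u$ bounded in $C^{p+1}$. By (\ref{flow}),
$$
\partial_tu+(-1)^{k+1}g^{i_1j_1}\cdots g^{i_{k+1}j_{k+1}}\,\partial_{i_1j_1\ldots i_{k+1}j_{k+1}}u\;=\;F(\partial u,\ldots,\partial^{p-1}u)\:,
$$
where $g=g(\partial u)$ and $F$ is smooth. Since $\partial_tu$ is bounded, interpolation shows that the derivatives of $u$ up to order $p$ are H\"older continuous in space and time. The parabolic Schauder estimates, applied to the equation and to its derivatives, give all the bounds. If $\kappa$ is bounded up to a finite time, the flow thus converges smoothly to an immersion, and (P1) extends it.\fin

\begin{Lm}\label{blow}
Let $\bp_{i,s}$ be closed flows on $[0,s_i]$ with $s_i^{1/p}\max\kappa(s_i)\ge\eta>0$. There are $s_i'\le s_i$ and $\lambda_i\le s_i^{1/p}/\eta$ with the following property. Along a subsequence, the immersions $\bp_{i,s_i'}$, translated and dilated by $1/\lambda_i$, converge smoothly on compact sets to a complete connected immersion with $\max\kappa=1$. If $\N$ is bounded and the energy dissipated on $[0,s_i]$ tends to zero, the limit is a bubble.
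\end{Lm}
\pf Let $(x_i,s_i')$ maximise $s^{1/p}\kappa$, and put $\lambda_i:=1/\kappa(x_i,s_i')$. After parabolic rescaling, $\kappa\le2$ on a time interval of length at least $\eta^p/2$ ending at $s_i'$. Lemma~\ref{schauder} and (P2) give a limit flow based at $x_i$, with all $\nabla^j\bh$ bounded. The dissipation $\iint|\bW|^2$ is invariant under the rescaling. If it tends to zero, the limit has $\bW=\vec0$. The bound on $\N$ and the volume growth (\ref{area}) pass to the limit.\fin

\end{document}
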